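# A short proof of the local twisted Gan–Gross–Prasad conjecture for GL(V)/U(V)

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E/F$ be a quadratic extension of $p$-adic fields. Gan, Gross and Prasad conjectured that a generic irreducible representation of $\mathrm{GL}_n(E)$ maps nontrivially to the Weil representation of $\mathrm U(V)$ for exactly one skew-Hermitian space $V$. They also predicted that the multiplicity is one and that a Rankin–Selberg root number determines $V$. Le proved this for tempered representations by comparing two local trace formulas. We give a short local proof that uses no trace formula. It covers all generic representations and all $p$.

## 1. Introduction

Let $F$ be a finite extension of $\mathbb Q_p$, and $E/F$ a quadratic extension with conjugation $\sigma:z\mapsto\bar z$. Fix a nontrivial character $\psi$ of $F$ and put $\psi_E=\psi\circ\mathrm{Tr}_{E/F}$. Fix a character $\mu$ of $E^\times$ with $\mu|_{F^\times}=\omega_{E/F}$.

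There are two nondegenerate skew-Hermitian spaces $V$ of dimension $n$, distinguished by $\mu(\det V)$. Each $\mathrm U(V)$ is a subgroup of $G=\mathrm{GL}_n(E)\cong \mathrm{GL}(V)$ and has a Weil representation $\omega_V=\omega_{V,\psi,\mu}$. For a smooth representation $\pi$ of $G$ put
$$m_V(\pi)=\dim\mathrm{Hom}_{\mathrm U(V)}(\pi,\omega_V),\qquad m(\pi)=\sum_V m_V(\pi).$$
If $\pi$ is irreducible with central character $\omega_\pi$, put
$$\eta(\pi)=\epsilon(\tfrac12,\pi\times{}^\sigma\pi^\vee\times\mu^{-1},\psi_E)\,\omega_\pi(-1)^n\,\omega_{E/F}(-1)^{n(n-1)/2}.$$

**Theorem.** *Let $\pi$ be an irreducible smooth representation of $G$.*

1. *We have $m(\pi)\le1$. Equality holds if $\pi$ is generic, and in particular if $\pi$ is tempered.*
2. *If $m_V(\pi)\neq0$, then $\mu(\det V)=\eta(\pi)$.*

**Previous results.** The theorem contains the $p$-adic case of [GGP, Conjecture 2.1]. Gan, Gross and Prasad verified their conjecture for $n\le2$, for unitary principal series and for the Steinberg representation. They also reduced the tempered case to discrete series.

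Le [Le1] proved the tempered case. His proof establishes finiteness of multiplicities and the spectral expansions of a local relative trace formula and of a twisted one. It then compares the two by descent, germ expansions and twisted endoscopy. In [Le2, §1] he notes that it requires $p\ne2$. To my knowledge it is the only previous proof for general $n$.

**What is new.** The proof below needs none of that machinery, no global argument and no result of [Le1]. It also gives more: it includes $p=2$, nontempered generic representations, and the bound $m(\pi)\le 1$ for all irreducible $\pi$. There are three steps.

- *Existence* (§3). An induced representation of $\mathrm{GL}_{2n}(E)$ has an obvious invariant form $\Lambda$, supported on a closed orbit. After the two inducing factors are exchanged, only open orbits can carry such a form.
- *Uniqueness* (§4). For supercuspidal $\pi$, Gelfand's trick on almost all double cosets gives $m(\pi)\le1$.
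- *The sign* (§5). We compute one rank-one Fourier coefficient of $\Lambda$ in the two induced models. One answer is a positive multiple of $\mu(\det V)^{-1}$, and the other is a nonnegative multiple of $\eta(\pi)^{-1}$. This comparison is the main new idea.

The orbit analysis in §3 follows [GGP, §4]. The exchange argument was used by Matringe [Ma] for quaternionic symplectic periods; he finds it implicit in work of Verma and Sharma–Verma. That almost all double cosets suffice for supercuspidal representations is an idea of Prasad [Pr] and Hakim [Ha]. The Fourier coefficient in §5 is modelled on Shahidi's local coefficient [Sh].

**Notation.** Let $|\cdot|$ be the normalized absolute value of $E$. For a matrix or operator $g$ write
$$|g|=\nu(g)=|\det g|,\qquad \mu(g)=\mu(\det g),\qquad \xi(g)=\mu(g)^{-1}|g|^{1/2}.$$
Note that $\mu(\bar z)=\mu(z)^{-1}$. For matrices put $g^*={}^t\bar g$ and $g^{-*}=(g^*)^{-1}$. The centre of $G$ is $Z$, and $\times$ denotes normalized induction. Inner products $(\ ,\ )$ and skew-Hermitian forms $\langle\ ,\ \rangle$ are linear in the first variable. We identify $u\otimes\bar u'$ with the operator $w\mapsto(w,u')u$.

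We use the following classical facts about $\mathrm{GL}_n$.

**(G1)** [GK] For irreducible $\pi$, the representation $g\mapsto\pi({}^tg^{-1})$ is isomorphic to $\pi^\vee$.

**(G2)** [Ze, §9] The essentially square-integrable representations are the unique irreducible quotients $\delta(\tau,k)$ of $\tau\times\tau\nu\times\dots\times\tau\nu^{k-1}$, with $\tau$ supercuspidal. Their nonzero Jacquet modules for maximal parabolics are $\delta(\tau\nu^i,k-i)\otimes\delta(\tau,i)$. If $\delta,\delta'$ are unitary discrete series of $G$, then $\delta\times\delta'\nu^{-1/2}$ is irreducible and isomorphic to $\delta'\nu^{-1/2}\times\delta$.

Every irreducible $\pi$ is the Langlands quotient of a standard module $\delta_1\nu^{s_1}\times\dots\times\delta_l\nu^{s_l}$, where the $\delta_i$ are unitary discrete series and $s_1\ge\dots\ge s_l$. If $\pi$ is generic, it equals this module.

**(G3)** [JPSS] Rankin–Selberg $\gamma$-factors are multiplicative in the cuspidal support, and $\epsilon$-factors are multiplicative in the Langlands data. The poles of $L(s,\pi\times\pi')$ lie in $\mathrm{Re}\,s\le0$ for tempered pairs, and on $\mathrm{Re}\,s=0$ for unitary supercuspidal pairs. The functional equation is recalled in §5.4.

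Conjugation by $\sigma$ shows that $\pi\times{}^\sigma\pi^\vee\mu^{-1}$ and its dual have the same $L$-factor. So for tempered $\pi$, the $\gamma$- and $\epsilon$-factors of this pair agree at $\frac12$.

## 2. The Weil representation

We use the normalization of [Le1]. Put $[v,w]=\mathrm{Tr}_{E/F}\langle v,w\rangle$. Let $(\rho,S_V)$ be the smooth irreducible unitary Heisenberg representation, with
$$\rho(v)\rho(w)=\psi(\tfrac12[v,w])\rho(v+w).$$
Then $\omega_V$ acts unitarily on $S_V$, and $\omega_V(\gamma)\rho(v)\omega_V(\gamma)^{-1}=\rho(\gamma v)$. We use three standard facts. The first two come from the construction of the splitting and the mixed model [Ku, HKS].

**(W1)** The restriction of $\omega_{V_1\oplus V_2}$ to $\mathrm U(V_1)\times \mathrm U(V_2)$ is $\omega_{V_1}\otimes\omega_{V_2}$.

**(W2)** Let $Y\subset V$ be isotropic. The $\rho(Y)$-coinvariants of $S_V$ are $S_{Y^\perp/Y}$. An element $q\in\mathrm U(V)$ stabilizing $Y$ acts on them by $\bar\xi(q|_Y)\,\omega_{Y^\perp/Y}(q)$. This quotient is also the space of coinvariants under the group $Z_Y$ of elements fixing $Y^\perp$ pointwise.

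**(W3)** No character of $\mathrm U(1)$ occurs in the Weil representations of both skew-Hermitian lines. This is the rank-one dichotomy of Moen and Rogawski; see [GGP, Theorem 3.1] and [HKS].

Let $d_Vv$ be the self-dual measure for $\psi([v,w])$. The *Weyl symbol* of an operator $a\in S_V\otimes\bar S_V$ is
$$\hat a(v)=\int_V\mathrm{tr}(a\rho(w))\,\psi([v,w])\,d_Vw .$$
By the Heisenberg orthogonality relations and Fourier inversion, $a\mapsto\hat a$ is a bijection onto the Schwartz space $\mathcal S(V)$, and
$$\mathrm{tr}\,a=\int\hat a\,d_Vv,\qquad \mathrm{tr}(aa')=\int\hat a\,\hat a'\,d_Vv,\qquad \big(\omega_V(\gamma)a\,\omega_V(\gamma)^{-1}\big)^\wedge=\hat a\circ\gamma^{-1}.\tag{2.1}$$

**Lemma 1.** *Let $A\in\mathfrak u(V)$ with $1-A$ invertible, and let $\gamma=(1+A)(1-A)^{-1}$. Then*
$$\mathrm{tr}(\omega_V(\gamma)^{-1}a)=\xi(1+A)\int_V\hat a(v)\,\psi_E(-\langle Av,v\rangle)\,d_Vv.$$

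*Proof.* Let $V^-$ be $V$ with the negated form. Realize $S_{V\oplus V^-}$ as $S_V\otimes\bar S_V$, with $\rho(v,w)a=\rho(v)a\rho(-w)$. By (W1), $(\gamma,1)$ acts as left multiplication by $\omega_V(\gamma)$.

The form $a\mapsto\mathrm{tr}\,a$ is invariant under the Lagrangian $\Delta^+=\{(v,v)\}$. The form $a\mapsto\hat a(0)$ is invariant under $\Delta^-=\{(v,-v)\}$, and $\hat a(v)=(\rho(-v,-v)a)^\wedge(0)$.

Let $n_A$ be the isometry that fixes $\Delta^-$ pointwise and sends $(v,v)$ to $(v+Av,v-Av)$. By (W2) it preserves $a\mapsto\hat a(0)$. The Heisenberg relation then gives
$$(n_Aa)^\wedge(v)=\psi_E(\langle Av,v\rangle)\,\hat a(v).$$
The element $(\gamma,1)^{-1}n_A$ stabilizes $\Delta^+$ and acts there by $1-A$. By (W2) it multiplies the trace by $\bar\xi(1-A)=\xi(1+A)$. Apply this to $n_A^{-1}a$. ∎

The elements $\gamma$ in Lemma 1 are dense in $\mathrm U(V)$. We draw three consequences.

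**Admissibility.** Average Lemma 1 over $A$ in a small lattice. The symbol of the resulting averaging operator is the characteristic function of a compact open set, so this operator has finite rank. Hence $\omega_V$ is admissible. It follows that $\mathrm{Hom}_{\mathrm U(V)}(\pi,\omega_V)$ is the dual of the space of coinvariants
$$\mathcal M_V(\pi)=(\pi\otimes\bar\omega_V)_{\mathrm U(V)}.$$

**Restriction of scalars.** Let $K/F$ be a finite extension such that $L=K\otimes E$ is a field. Let $V=L$ with the form $\mathrm{Tr}_{L/E}(\beta v\bar w)$, where $\bar\beta=-\beta$. On the norm-one group $L^1$, the representation $\omega_V$ is the Weil representation of the line $(L,\beta v\bar w)$ over $K$, formed with $\psi\circ\mathrm{Tr}_{K/F}$ and $\mu\circ N_{L/E}$. Indeed, Lemma 1 gives the same formula for both.

**Transposition** (cf. [MVW, Ch. 4]). A *conjugation* of $V$ is a conjugate-linear involution $j$ with $\langle jv,jw\rangle=\langle w,v\rangle$. Conjugating coordinates in an orthogonal basis gives one, and any two differ by an element of $\mathrm U(V)$. By the Stone–von Neumann theorem there is an antiunitary operator $J$ on $S_V$ with $J\rho(v)J^{-1}=\rho(jv)$.

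Write $\dagger$ for adjoints. Define linear anti-involutions $g^\top=jg^\dagger j$ on $\mathrm{End}(V)$ and $a^\top=Ja^\dagger J^{-1}$ on operators. Then
$$(a^\top)^\wedge=\hat a\circ j,\qquad \omega_V(\gamma)^\top=\omega_V(\gamma^\top).\tag{2.2}$$
The first identity follows from $\rho(w)^\top=\rho(-jw)$. The second follows from the first and Lemma 1, since $\langle Ajv,jv\rangle=\langle A^\top v,v\rangle$ and $\det(1+A^\top)=\det(1+A)$.

## 3. Induced representations and existence

Let $\pi_i$ be a finite-length representation of $\mathrm{GL}_{n_i}(E)$, with $n_1+n_2=n$. We view $\pi_1\times\pi_2$ as a space of sections over the Grassmannian of $n_1$-dimensional subspaces $W\subset V$. Let $(\pi_1\times\pi_2)^{\rm nd}$ consist of the sections supported on the open set of nondegenerate subspaces.

An irreducible representation of $\mathrm{GL}_d(E)$ has *exponent* $r$ if its central character has absolute value $|t|^{dr}$.

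**Lemma 2.** *Suppose that $r_2-r_1\ne\frac12$ whenever, for some $1\le d\le\min(n_1,n_2)$,*

- *$r_1$ is an exponent of the first factor in the normalized Jacquet module of $\pi_1$ of type $(d,n_1-d)$, and*
- *$r_2$ is an exponent of the last factor in that of $\pi_2$ of type $(n_2-d,d)$.*

*Then inclusion induces an isomorphism $\mathcal M_V((\pi_1\times\pi_2)^{\rm nd})\cong\mathcal M_V(\pi_1\times\pi_2)$, and*
$$\mathcal M_V(\pi_1\times\pi_2)\cong\bigoplus_{V_1\oplus V_2\cong V}\mathcal M_{V_1}(\pi_1)\otimes\mathcal M_{V_2}(\pi_2).$$
*The sum is over isometry classes with $\dim V_i=n_i$.*

*Proof.* By Witt's theorem, $\mathrm U(V)$ has finitely many orbits, classified by the isometry class of $W$. By (W1), the nondegenerate orbits contribute the displayed sum. It therefore suffices to show that each other orbit contributes nothing to the smooth homology $H_*(\mathrm U(V),-\otimes\bar\omega_V)$.

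Let $Y=W\cap W^\perp$ have dimension $d>0$. The stabilizer of $W$ is $S=S_0\ltimes N_Y$. Here $N_Y$ is the unipotent radical of the stabilizer of $Y$, and
$$S_0=\mathrm{GL}(Y)\times \mathrm U(W/Y)\times \mathrm U(W^\perp/Y).$$
By Shapiro's lemma (see [BD]) and the exactness of $N_Y$-coinvariants, the orbit contributes $H_*(S_0,\mathcal N)$, where
$$\mathcal N=\big(\pi_1\otimes\pi_2\otimes\delta_{n_1,n_2}^{1/2}\delta_S^{-1}\otimes\bar\omega_V\big)_{N_Y}$$
and the $\delta$'s are modulus characters.

The group $Z_Y$ acts trivially on $W$ and on $V/W$. By (W2), taking its coinvariants replaces $\bar\omega_V$ by $\xi\otimes\bar\omega_{Y^\perp/Y}$. The quotient $N_Y/Z_Y$ is the product of the unipotent radicals attached to $Y\subset W$ and to $Y^\perp/W\subset V/W$. Taking its coinvariants produces the two Jacquet modules in the statement.

Consider a scalar $t\in \mathrm{GL}(Y)$ with $|t|\neq1$. It acts on $V/Y^\perp$ by $\bar t^{-1}$. The modulus characters cancel, because
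$$\delta^{1/2}_{d,n_1-d,n_2-d,d}(t)=|t|^{d(n-d)}=\delta_S(t).$$
So the generalized eigenvalues of $t$ on $\mathcal N$ have absolute value $|t|^{d(r_1-r_2+1/2)}\ne1$, and $t-1$ is invertible on $\mathcal N$. But $t$ is central in $S_0$, so it acts trivially on homology. Hence $H_*(S_0,\mathcal N)=0$. ∎

Now let $\pi$ be a unitary discrete series of $G$, and put $\pi^\flat(g)=\xi(g)^{-1}\bar\pi(g^{-*})$. This is a unitary discrete series twisted by $\nu^{-1/2}$. We realize $\pi\otimes\pi^\flat$ on the space of operators $\mathcal E=\pi\otimes\bar\pi$ by
$$(g_1,g_2)\cdot x=\xi(g_2)^{-1}\pi(g_1)\,x\,\pi(g_2^*).$$
Thus
$$I=\pi\times\pi^\flat\qquad\text{and}\qquad I'=\pi^\flat\times\pi$$
are spaces of $\mathcal E$-valued functions on $\mathrm{GL}_{2n}(E)$. For $b\in M_n(E)$ put $\mathbf n(b)=\left(\begin{smallmatrix}1&0\\ b&1\end{smallmatrix}\right)$, and abbreviate $f(\mathbf n(b))$ to $f(b)$.

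Give $\mathbb V=Y\oplus Y'=E^n\oplus E^n$ a Gram matrix that is an $F^\times$-multiple of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. In the Schrödinger model, $\bar\omega_{\mathbb V}$ acts on $\mathcal S(E^n)$, and $\phi\mapsto\int\phi$ is the $Y$-invariant form. We choose the multiple so that $\mathbf n(y)$, for $y=y^*$, acts as multiplication by $\psi_E(v^*yv)$.

Let $Q\subset\mathrm U(\mathbb V)$ be the stabilizer of $Y$. For $f'\in I'$, consider the function $g\mapsto\mathrm{tr}f'(g)\cdot\int\bar\omega_{\mathbb V}(g)\phi$. Left translation by an element of $Q$ acting on $Y$ by $g_1$ multiplies it by $|g_1|^n\xi(g_1)^{-1}\xi(g_1)$, which is the modulus character of $Q$. So it can be integrated over the compact space $Q\backslash\mathrm U(\mathbb V)$. This gives an invariant form on $I'\otimes\bar\omega_{\mathbb V}$:
$$\Lambda(f',\phi)=\int_{y=y^*}\mathrm{tr}f'(y)\,\theta_\phi(y)\,dy,\qquad\theta_\phi(y)=\int_{E^n}\phi(v)\psi_E(v^*yv)\,dv.\tag{3.1}$$
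Taking $f'$ supported near $b=0$ shows that $\Lambda\neq0$.

**Proposition 3.** *If $\pi$ is a unitary discrete series, then $m(\pi)\ge1$.*

*Proof.* By (G2) we have $I\cong I'$, so $\mathcal M_{\mathbb V}(I)\ne0$. Lemma 2 applies to $I$, since $r_1\ge0$ and $r_2\le-\frac12$. Hence $\mathcal M_{V_1}(\pi)\ne0$ for some $V_1$. ∎

## 4. Uniqueness for supercuspidal representations

In §§4–5, $\pi$ is unitary and supercuspidal, with formal degree $d_\pi$. Its matrix coefficients have compact support on $H=\mathrm U(V)$. So we can define a Hermitian form on $\mathcal M_V(\pi)$ by
$$\alpha_V(u\otimes\bar\phi,\,u'\otimes\bar\phi')=\int_H(\pi(\gamma)u,u')\,\overline{(\omega_V(\gamma)\phi,\phi')}\,d\gamma .$$
For $z=\sum u_i\otimes\bar\phi_i$, define $\ell_z\in\mathrm{Hom}_H(\pi,\omega_V)$ by
$$\ell_z(u)=\sum_i\int_H(\pi(\gamma)u,u_i)\,\omega_V(\gamma)^{-1}\phi_i\,d\gamma.$$
Then $(\ell_zu,\phi)=\alpha_V(u\otimes\bar\phi,z)$, and $g\mapsto\ell_z(\pi(g)u)$ has compact support modulo $ZH$.

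**Lemma 4.** *The form $\alpha_V$ is positive definite on $\mathcal M_V(\pi)$.*

*Proof.* For any $\ell\in\mathrm{Hom}_H(\pi,\omega_V)$, unfolding and Schur orthogonality give
$$\int_{ZH\backslash G}\big(\ell(\pi(g)u),\ell_z(\pi(g)u)\big)\,dg=d_\pi^{-1}\|u\|^2\sum_i(\ell u_i,\phi_i).$$
Taking $\ell=\ell_z$ shows that $\alpha_V(z,z)\ge0$, with equality only if $\ell_z=0$. In that case the identity shows that every $\ell$ kills $z$, so $z=0$ in $\mathcal M_V(\pi)$. ∎

**Proposition 5.** *We have $m(\pi)\le1$.*

*Proof.* Let $V,V'$ be two skew-Hermitian structures on $E^n$, either equal or non-isometric. Denote their groups by $H,H'$ and their Weil representations by $\omega,\omega'$. For a matrix coefficient $f$ of $\pi$ and operators $a\in S_V\otimes\bar S_{V'}$, $a'\in S_{V'}\otimes\bar S_V$, put
$$O_g(f,a,a')=\int_{H\times H'}f(\gamma g\gamma'^{-1})\,\mathrm{tr}\big(\omega(\gamma)^{-1}a\,\omega'(\gamma')\,a'\big)\,d\gamma\,d\gamma'.$$
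Changing variables gives
$$O_{\gamma g\gamma'^{-1}}(f,a,a')=O_g\big(f,a,\omega'(\gamma')^{-1}a'\omega(\gamma)\big).\tag{4.1}$$

*Step 1: convergence.* Let $\Xi$ be the Harish-Chandra function of $G$. Left or right averaging over the $\mathrm{GL}_n(\mathcal O_E)$-double coset of $\gamma$ has norm at most $\Xi(\gamma)$ on $L^2(Z\backslash G)$ [CHH]. So for every compact $C\subset Z\backslash G$,
$$\int_C|f(\gamma g\gamma'^{-1})|\,dg\ll\Xi(\gamma)\Xi(\gamma').$$
Moreover $\int_H\Xi(\gamma)\,|(\omega(\gamma)\phi,\phi_0)|\,d\gamma<\infty$. To see this, use the Cartan decomposition of $H$, with split-torus coordinates $|t_1|\le\dots\le|t_r|\le1$. Let $\delta_0$ be the modulus character of a minimal parabolic of $H$. Then:

- the double coset of $t$ has volume $O(\delta_0(t)^{-1})$;
- $\Xi(t)$ is $O(\delta_0(t))$ up to logarithmic factors, by [Wa, II.1] and $\mathrm{Lie}\,G=\mathrm{Lie}\,H\otimes E$;
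- the Weil coefficient is $O(|t_1\cdots t_r|^{1/2})$, by the mixed model.

The resulting sum converges. Hence the triple integral over $C\times H\times H'$ converges absolutely. All our vector spaces have countable dimension, so off an $H\times H'$-stable null set, $O_g$ converges absolutely for all data.

*Step 2: generic double cosets.* Define a self-adjoint operator $s$ on $V$ by $\langle sv,w\rangle=\langle g^{-1}v,g^{-1}w\rangle'$. For almost all $g$ it has distinct eigenvalues. Then $F[s]=\prod K_i$ is an étale algebra of degree $n$. We may identify $V$ with
$$\mathcal L=E[s]=\prod L_i,\qquad L_i=K_i\otimes E,$$
so that $\langle v,w\rangle=\mathrm{Tr}_{\mathcal L/E}(\beta v\bar w)$ with $\bar\beta=-\beta$. The form transported from $V'$ by $g$ has $\beta s$ in place of $\beta$. The torus $T=\{t\in\mathcal L:t\bar t=1\}$ lies in $H\cap gH'g^{-1}$.

Suppose that $s$ is not of the form $r\bar r$ with $r\in\mathcal L^\times$. Then some $L_i$ is a field and $s_i$ is not a norm from it. By (W1), restriction of scalars and (W3), the compact group $L_i^1\subset T$ has no character in common on $S_V$ and $S_{V'}$. Averaging (4.1) over this group gives $O_g=0$.

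If $s=r\bar r$, then $rg:V'\to V$ is an isometry. In particular,
$$O_g=0\ \text{ for almost all }g\quad\text{if }V\not\cong V'.\tag{4.2}$$

*Step 3: symmetry.* Let $V=V'$. Choose a conjugation $j$ and put $f^\top(g)=f(g^\top)$. By (G1) this is again a coefficient of $\pi$. We claim that for almost all $g$,
$$O_g(f,a,a')=O_g(f^\top,a^\top,a').\tag{4.3}$$
Changing $j$ conjugates $f^\top$ and $a^\top$ by the same element of $H$, which leaves the right side unchanged. So we may choose $j$ depending on $g$.

By Step 2 we may assume that $s=r\bar r$, and then by (4.1) that $g=r^{-1}\in\mathcal L$. Take $j(v)=\bar v$ on $V=\mathcal L$, so that $g^\top=g$. Transposing the integrand and using (2.2) gives
$$O_g(f,a,a')=O_g(f^\top,a^\top,a'^\top).$$
By (4.1) and (2.1), $O_g$ depends on $a'$ only through the image of $\hat a'$ in the coinvariants $\mathcal S(\mathcal L)_T$. It remains to check that $j$ acts trivially on these coinvariants. We do this factor by factor.

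If $L_i$ is a field, it holds because $L_i^1$ is compact and $\bar v\in L_i^1v$.

If $L_i=K\times K$, the coinvariants are $\mathcal S(K)\otimes_{\mathbb C[K^\times]}\mathcal S(K)$, and $j$ swaps the factors. Any two elements of $\mathcal S(K)$ lie in a cyclic submodule. Indeed, one can take the generator $1_{\mathcal O_K}+\sum_\chi\chi1_{\mathcal O_K^\times}$, summed over sufficiently many nontrivial characters of $\mathcal O_K^\times$. Since $\mathbb C[K^\times]$ is commutative, the swap is the identity. This proves (4.3).

*Step 4: conclusion.* Take pure tensors $z=u\otimes\bar\phi$ and $z_0=u_0\otimes\bar\phi_0$ for $V$, and similarly $z',z_0'$ for $V'$. Put
$$f(g)=(\pi(g)u',u),\qquad a=\phi\otimes\bar\phi',\qquad a'=\phi_0'\otimes\bar\phi_0.$$
By Step 1 and Schur orthogonality,
$$\int_{Z\backslash G}O_g(f,a,a')\,\overline{(\pi(g)u_0',u_0)}\,dg=d_\pi^{-1}\,\alpha_{V'}(z',z_0')\,\overline{\alpha_V(z,z_0)}.$$
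If $V\not\cong V'$, then (4.2) shows that $\alpha_V=0$ or $\alpha_{V'}=0$.

Let $V=V'$. By (G1) there is an antiunitary $J_\pi$ with $J_\pi\pi(g^\top)^{-1}=\pi(g)J_\pi$. Put $\tilde z=J_\pi u\otimes\overline{J\phi}$. Passing from $(f,a)$ to $(f^\top,a^\top)$ replaces $(z,z')$ by $(\tilde z',\tilde z)$. So (4.3) gives
$$\alpha_V(z',z_0')\,\overline{\alpha_V(z,z_0)}=\alpha_V(\tilde z,z_0')\,\overline{\alpha_V(\tilde z',z_0)}.$$
If $\alpha_V(z,z_0)\neq0$, then every $\alpha_V(z',\cdot)$ is a multiple of $\alpha_V(\tilde z,\cdot)$. Thus $\alpha_V$ has rank at most one. Lemma 4 completes the proof. ∎

For $x\in\mathcal E$ define
$$\mathcal P_V(x)=\int_{\mathrm U(V)}\mathrm{tr}(\pi(\gamma)x)\,\omega_V(\gamma)^{-1}\,d\gamma\ \in S_V\otimes\bar S_V.$$
Its matrix coefficients are values of $\alpha_V$. So $\mathcal P_V=0$ if $m_V(\pi)=0$. Otherwise, for a unit vector $z$ of the line $\mathcal M_V(\pi)$,
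$$\mathcal P_V(u\otimes\bar u')=\ell_zu\otimes\overline{\ell_zu'}.\tag{4.4}$$
In particular, $g\mapsto\mathcal P_V(\pi(g)x\pi(g)^{-1})$ has compact support modulo $Z\,\mathrm U(V)$.

## 5. The sign for supercuspidal representations

**Proposition 6.** *If $m_V(\pi)\ne0$, then $\mu(\det V)=\eta(\pi)$.*

We keep $I$, $I'$, $\mathbb V$ and $\Lambda$ from §3. Write matrices as $b=h+y$ with $h^*=-h$ and $y^*=y$. Choose additive Haar measures with $db=dh\,dy$, and put $d^\times c=|c|^{-n}dc$. Let $dv$ be self-dual for $\psi_E(w^*v)$.

### 5.1. A kernel

Let $X$ be the set of invertible skew-Hermitian matrices. Each $h\in X$ defines a space $V_h=(E^n,\,w^*hv)$, with $\mu(\det V_h)=\mu(h)$ and $d_{V_h}v=|h|^{1/2}dv$.

For Hermitian $y$, put $A=h^{-1}y\in\mathfrak u(V_h)$. Then $\langle Av,v\rangle=v^*yv$, and the Cayley transform of $A$ is
$$\gamma=(h-y)^{-1}(h+y).$$
Since $\gamma^{-1}d\gamma=2(1+A)^{-1}dA\,(1-A)^{-1}$, the formula
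$$d\gamma=|h|^{n/2}\,|h+y|^{-n}\,dy\tag{5.1}$$
defines a Haar measure on $\mathrm U(V_h)$. These measures are compatible with the isometries $g:V_{g^*hg}\to V_h$. Using them, put
$$\kappa(x;h,v)=\mu(h)^{-1}\,|h|^{(1-n)/2}\;\mathcal P_{V_h}(x)^\wedge(v).$$
By transport of structure,
$$\kappa(x;g^*hg,v)=|g|^{1-n}\,\kappa(\pi(g)x\pi(g)^{-1};h,gv).\tag{5.2}$$

Let $\varpi$ be a uniformizer of $F$. By (5.2) and the last sentence of §4, the map $h\mapsto\kappa(x;h,\cdot)\in\mathcal S(E^n)$ is locally constant on $X$, and its support is compact modulo $\varpi^{2\mathbb Z}$. Taking $g=\varpi\cdot1$ in (5.2) gives
$$\kappa(x;\varpi^2h,v)\,d(\varpi^2h)=|\varpi|^n\,\kappa(x;h,\varpi v)\,dh.\tag{5.3}$$
Hence $\sup_v|\kappa(x;h,v)|$ is integrable over bounded sets of $h$. For fixed $v\ne0$, the function $\kappa(x;\cdot,v)$ has bounded support.

### 5.2. The form $\Lambda$ in the model $I$

Let $\Omega$ be the open cell of $n$-dimensional subspaces of $\mathbb V$ transverse to $Y'$. The matrix $b=h+y$ corresponds to the subspace $\{(w,-bw)\}\in\Omega$, which is nondegenerate exactly when $h\in X$. Let $I_\Omega\subset I$ and $I'_\Omega\subset I'$ consist of the sections supported in $\Omega$. Both are identified with $C_c^\infty(M_n(E),\mathcal E)$.

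Let $M:I\to I'$ be the standard intertwining operator,
$$Mf(g)=\int_{M_n(E)} f\left(\left(\begin{smallmatrix}0&1\\1&c\end{smallmatrix}\right)g\right)dc.$$
It converges absolutely against smooth linear forms on $\mathcal E$, because $I$ is a standard module with distinct exponents [Wa, IV.2]. From
$$\begin{pmatrix}0&1\\1&c\end{pmatrix}=\begin{pmatrix}-c^{-1}&1\\0&c\end{pmatrix}\mathbf n(c^{-1})$$
and the substitution $c\mapsto c^{-1}$, we get
$$Mf(b)=\int_G\xi(c)\,\pi(-c)\,f(b+c)\,\pi(c^{-*})\,d^\times c.\tag{5.4}$$

**Lemma 7.** *For $f\in I_\Omega$ and $\phi\in\mathcal S(E^n)$,*
$$\Lambda(Mf,\phi)=\int_{M_n(E)}\int_{E^n}\kappa(f(b);h,v)\,\psi_E(v^*bv)\,\phi(v)\,dv\,db,$$
*where $h$ is the skew-Hermitian part of $b$.*

*Proof.* The trace is not a smooth form on $\mathcal E$, so we first justify applying it to (5.4). The function $c\mapsto f(b+c)$ and its values are invariant on both sides under a small compact open subgroup of $G$. So the truncations of (5.4) to $|c|\ge\varepsilon$ lie in one finite-dimensional subspace of $\mathcal E$. Therefore
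$$\mathrm{tr}\,Mf(y)=\lim_{\varepsilon\to0}\int_{|c|\ge\varepsilon}\xi(c)\,\mathrm{tr}\big(\pi(-c^{-*}c)f(y+c)\big)\,d^\times c.$$

Suppose first that $f$ is supported where $h\in X$. Insert the last formula in (3.1), and change variables from $(y,c)$ to $(b,y')$, where $b=y+c$ and $c=h+y'$. Then $-c^{-*}c$ is the Cayley transform $\gamma$ of $h^{-1}y'$.

Let $a_b$ be the operator on $S_{V_h}$ with symbol $\phi(v)\psi_E(v^*bv)$. Since $\psi_E(v^*hv)=1$, Lemma 1 gives
$$\xi(c)\,\theta_\phi(y)=\mu(h)^{-1}\,\mathrm{tr}\big(\omega_{V_h}(\gamma)^{-1}a_b\big).$$
By (5.1), the integral over $y'$ becomes an integral over $\mathrm U(V_h)$. Its integrand is bounded and compactly supported, locally uniformly in $b$. So the double integral converges absolutely, and
$$\Lambda(Mf,\phi)=\int\mu(h)^{-1}|h|^{-n/2}\,\mathrm{tr}\big(\mathcal P_{V_h}(f(b))\,a_b\big)\,db.$$
By (2.1), this is the required formula.

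To remove the support condition, let $\mathcal U$ be the set of nondegenerate $n$-dimensional subspaces of $\mathbb V$. For any $f\in I$ and any $\phi$, consider the distribution
$$\varphi\mapsto\Lambda(M(\varphi f),\phi),\qquad\varphi\in C_c^\infty(\mathcal U).$$
On $\mathcal U\cap\Omega$ we have just computed it, and by §5.1 its density is locally integrable on all of $\Omega$. By invariance, the same holds for every $\mathrm U(\mathbb V)$-translate of $\Omega$.

These translates cover the compact Grassmannian. Indeed, Hermitian matrices are Zariski dense in $M_n(E)$, so every $n$-dimensional subspace is transverse to some Lagrangian $\{(yw,w)\}$.

The distribution is therefore a finite measure on $\mathcal U$. Its total mass defines an invariant form on $I\otimes\bar\omega_{\mathbb V}$, which agrees with $\Lambda(Mf,\phi)$ for $f\in I^{\rm nd}$. By Lemma 2 the two forms are equal. For $f\in I_\Omega$, the total mass is the stated integral. ∎

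### 5.3. A rank-one Fourier coefficient

Let $v_0={}^t(0,\dots,0,1)$ and $\chi(b)=\psi_E(-v_0^*bv_0)$. For a lattice $L\subset M_n(E)$ and $x\in\mathcal E$, put $f_{L,x}(b)=1_L(b)\chi(b)x$. This defines an element of $I_\Omega$, and also one of $I'_\Omega$.

**Lemma 8.** *For every $x\in\mathcal E$ there is $x'\in\mathcal E$ such that $Mf_{L,x}=f_{L,x'}$ for all sufficiently large lattices $L$. Moreover,*
$$\mathrm{tr}\,x'=\int_X\kappa(x;h,v_0)\,dh.\tag{5.5}$$

*Proof.* Let $\mathbf N=\{\mathbf n(b)\}=\mathrm{Hom}(\mathbb V/Y',Y')$. We first show that $I'/I'_\Omega$ has no $(\mathbf N,\chi)$-coinvariants. By the localization principle [BZ1, §6], it suffices to check that at each $W\notin\Omega$ the fibre has no $\chi$-coinvariants under the stabilizer of $W$. This stabilizer contains
$$\mathbf N_1=\mathrm{Hom}(\mathbb V/Y',\,W\cap Y'),\qquad \mathbf N_2=\mathrm{Hom}(\mathbb V/(W+Y'),\,Y').$$
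The intersection $\mathbf N_1\cap\mathbf N_2$ acts trivially on the fibre, so we are done if $\chi$ is nontrivial on it.

Otherwise $W\neq Y'$ and, since $\chi$ has rank one, $\chi$ is trivial on $\mathbf N_1$ or on $\mathbf N_2$. The group $\mathbf N_1$ acts trivially on $\mathbb V/W$, and maps onto the unipotent radical of a proper parabolic of $\mathrm{GL}(W)$. The same holds for $\mathbf N_2$ with $W$ and $\mathbb V/W$ interchanged. In both cases the coinvariants vanish by supercuspidality.

Put $e_L=\int_L\chi(b)^{-1}\mathbf n(b)\,db$. It sends a section $f$ supported in $L$ to $f_{L,x}$, where $x=\int f\chi^{-1}$. Given $x$, choose $f\in I_\Omega$ with $\int f\chi^{-1}=x$. By the vanishing just proved, $Mf=f'+f''$, where $f'\in I'_\Omega$ and $e_Lf''=0$ for all large $L$. Since $e_L$ commutes with $M$, the first assertion holds with $x'=\int f'\chi^{-1}$.

Now take $L=L^-\oplus L^+$, with $L^-$ skew-Hermitian and $L^+$ Hermitian. Compute $\Lambda(Mf_{L,x},\phi)$ once by (3.1) and once by Lemma 7. Each answer is the integral of $\phi$ against a continuous function of $v$. Equating these functions at $v_0$ gives
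$$\mathrm{vol}(L^+)\,\mathrm{tr}\,x'=\mathrm{vol}(L^+)\int_{L^-}\kappa(x;h,v_0)\,dh.$$
For large $L^-$ this is (5.5). ∎

### 5.4. The root number

**Lemma 9.** *If $x=u\otimes\bar u$, then $\mathrm{tr}\,x'\in\eta(\pi)^{-1}\,\mathbb R_{\ge0}$.*

*Proof.* Let $\pi'(g)=\mu(g)^{-1}\pi(g^{-*})$, acting on the space of $\pi$. By (G1), $\pi'\cong{}^\sigma\pi^\vee\mu^{-1}$. Let $N\subset P\subset G$ be the upper unipotent and mirabolic subgroups, and $w_0$ the antidiagonal permutation matrix. Let $w\mapsto\mathsf W_w$ be the $\psi_E$-Whittaker model of $\pi$. Then
$$\mathsf W'_w(g)=\mu(g)^{-1}\mathsf W_w(w_0g^{-*})$$
is the $\psi_E^{-1}$-Whittaker model of $\pi'$.

By supercuspidality, restriction to $P$ identifies these models with $C_c^\infty(N\backslash P,\psi_E^{\pm1})$. Moreover, a pairing of these two spaces that transforms under $P$ by a given character $\nu^s$ is unique up to a scalar ([GK]; [BZ2, §3]). Using right-invariant measures, put
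$$B(u_1,u_2)=\int_{N\backslash P}\mathsf W_{u_1}(p)\,\mathsf W'_{u_2}(p)\,|p|^{-1/2}\,dp.$$
Uniqueness, applied in $(u_1,u_2)$ and in $(u_3,u_4)$, gives a constant $c_0$ with
$$\int_P(\pi(p)u_1,u_3)\,(\pi'(p)u_2,u_4)\,|p|^{-1/2}\,dp=c_0\,B(u_1,u_2)\,\overline{B(u_3,u_4)}.\tag{5.6}$$
Uniqueness also shows that the inner products of $\pi$ and $\pi'$ are positive multiples of that of $L^2(N\backslash P)$. Take $u_3=u_1\neq0$ and $u_4=u_2$, with $\mathsf W'_{u_2}=\overline{\mathsf W_{u_1}}$ on $P$. The integrand in (5.6) is then nonnegative and nonzero, so $c_0>0$.

For a nonzero row vector $r$, let $g_r\in G$ have last row $r$. Then $d^\times(pg_r)=|pg_r|^{-1}dp\,dr$ for suitably normalized $dp$. The Rankin–Selberg integral at $s=\frac12$ is
$$\Psi(\mathsf W_u,\mathsf W'_w,\Phi)=\int_{N\backslash G}\mathsf W_u(g)\mathsf W'_w(g)\Phi(v_0^*g)|g|^{1/2}dg=\int B(\pi(g_r)u,\pi'(g_r)w)\,|g_r|^{-1/2}\,\Phi(r)\,dr.$$
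Put $\widetilde{\mathsf W}(g)=\mathsf W(w_0\,{}^tg^{-1})$ and $\mathcal F\Phi(r')=\int\Phi(r)\psi_E(r\,{}^tr')\,dr$. The functional equation [JPSS, Theorem 2.7] reads
$$\Psi(\widetilde{\mathsf W}_u,\widetilde{\mathsf W}'_w,\mathcal F\Phi)=\omega_\pi(-1)^{n-1}\,\epsilon(\tfrac12,\pi\times\pi',\psi_E)\,\Psi(\mathsf W_u,\mathsf W'_w,\Phi).\tag{5.7}$$
Here we used the remark after (G3), and $\omega_{\pi'}(-1)^{n-1}=\omega_\pi(-1)^{n-1}$.

Fix $w$. Evaluating $Mf_{L,x}$ at $0$ by (5.4) gives
$$(x'w,w)=\omega_\pi(-1)\int_L(\pi(c)u,w)\,(\pi'(c)w,u)\,|c|^{1/2}\,\chi(c)\,d^\times c.$$
Let $L$ consist of the matrices whose last row lies in a large lattice $R$ and whose other rows lie in a much larger lattice. The coefficient $(\pi(c)u,w)$ has compact support modulo $Z$, so on its support the second condition follows from the first. With $\Phi(r)=1_R(r)\psi_E(-rv_0)$, formula (5.6) now gives
$$(x'w,w)=c_0\,\omega_\pi(-1)\,\Psi(\mathsf W_u,\mathsf W'_w,\Phi)\,\overline{B(w,u)}.$$

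Directly from the definitions,
$$\widetilde{\mathsf W}_u(\bar g)\,\widetilde{\mathsf W}'_w(\bar g)=\mu(w_0)\,\mathsf W_w(g)\,\mathsf W'_u(g),\qquad\mu(w_0)=\omega_{E/F}(-1)^{n(n-1)/2}.$$
Also, $\mathcal F\Phi$ has total mass one and is supported in a small neighbourhood of $v_0^*$. So for large $R$, the left side of (5.7) equals $\mu(w_0)B(w,u)$. Combining these formulas,
$$(x'w,w)=c_0\,\eta(\pi)^{-1}\,|B(w,u)|^2.$$
Since $x'\in\mathcal E$, its trace is a finite sum of such terms. ∎

### 5.5. Proof of Proposition 6

Let $x=u\otimes\bar u$ with $u\ne0$. By (5.5), Lemma 9 and (5.2),
$$\int_X\kappa(x;h,v)\,dh\in\eta(\pi)^{-1}\,\mathbb R_{\ge0}\qquad\text{for every }v\ne0.$$
By (5.3), the measure $\kappa(x;h,v)\,dh\,dv$ is invariant under $(h,v)\mapsto(\varpi^2h,\varpi^{-1}v)$. By §5.1 it has finite total variation modulo this map.

Choose fundamental domains $D_1$ for $\varpi^{\mathbb Z}$ on $E^n\setminus0$ and $D_2$ for $\varpi^{2\mathbb Z}$ on $X$. Computing the total mass in two ways, and using (2.1), we obtain
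$$\int_{D_1}\int_X\kappa(x;h,v)\,dh\,dv=\int_{D_2}\mu(h)^{-1}\,|h|^{-n/2}\,\mathrm{tr}\,\mathcal P_{V_h}(x)\,dh.$$
The left side lies in $\eta(\pi)^{-1}\mathbb R_{\ge0}$.

On the right side, Proposition 5 shows that only $h$ with $V_h\cong V$ contribute. For these $h$, (4.4) gives $\mathrm{tr}\,\mathcal P_{V_h}(x)\ge0$. This trace is not identically zero, because the translates of $u$ span $\pi$. So the right side lies in $\mu(\det V)^{-1}\mathbb R_{>0}$.

Both $\eta(\pi)$ and $\mu(\det V)$ have absolute value one, so they are equal. ∎

## 6. Proof of the Theorem

Twisting by $\nu^s$ changes neither $m_V$ nor $\eta$.

**Multiplicativity of $\eta$.** For irreducible $\pi_1,\pi_2$, the pair $\pi_2\times{}^\sigma\pi_1^\vee\mu^{-1}$ is the $\sigma$-conjugate of the dual of $\pi_1\times{}^\sigma\pi_2^\vee\mu^{-1}$. So the product of their $\epsilon$-factors at $\frac12$ is
$$\omega_{\pi_1}(-1)^{n_2}\,\omega_{\pi_2}(-1)^{n_1}\,\omega_{E/F}(-1)^{n_1n_2}.$$
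The same holds for their $\gamma$-factors, when these are finite and nonzero at $\frac12$. These signs cancel the cross terms in $\omega_\pi(-1)^n\omega_{E/F}(-1)^{n(n-1)/2}$. By (G3) we get
$$\eta(\pi)=\prod_i\eta(\delta_i),\qquad\eta(\delta(\tau,k))=\eta(\tau)^k,\tag{6.1}$$
where the $\delta_i$ are the discrete series in the standard module of $\pi$. The first identity uses $\epsilon$-factors. The second uses the factors $\gamma(s+i-j,\tau\times{}^\sigma\tau^\vee\mu^{-1},\psi_E)$, whose zeros and poles have $\mathrm{Re}\,s\in\mathbb Z$.

Say that a representation *has sign* $\zeta$ if its total multiplicity $m$ is $1$ and the contributing space has $\mu(\det V)=\zeta$. Under the hypothesis of Lemma 2, if $\pi_1$ and $\pi_2$ have signs $\zeta_1$ and $\zeta_2$, then $\pi_1\times\pi_2$ has sign $\zeta_1\zeta_2$.

**Supercuspidal representations.** By Propositions 3, 5 and 6, every supercuspidal $\tau$ has sign $\eta(\tau)$.

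**Discrete series.** For $k\ge2$, the representation $\delta(\tau,k)$ is a quotient of $\tau\times\delta(\tau\nu,k-1)$. Lemma 2 applies to this product, since $r_2-r_1=1$. By induction on $k$, the product has sign $\eta(\tau)^k$. Each $m_V$ can only decrease on passing to a quotient, and $m(\delta(\tau,k))\ge1$ by Proposition 3. So $\delta(\tau,k)$ has sign $\eta(\tau)^k=\eta(\delta(\tau,k))$.

**The general case.** Let $\Sigma=\delta_1\nu^{s_1}\times\dots\times\delta_l\nu^{s_l}$ be the standard module of $\pi$. Lemma 2 applies to the first factor and the product of the others. Indeed, (G2) and the geometric lemma [BZ2] give $r_1\ge s_1\ge s_2\ge r_2$. By induction on $l$ and (6.1), $\Sigma$ has sign $\eta(\pi)$.

Finally, $\pi$ is a quotient of $\Sigma$, so $m_V(\pi)\le m_V(\Sigma)$ for each $V$. If $\pi$ is generic, then $\pi=\Sigma$. This proves both parts of the Theorem. ∎
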